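\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Oo}{\mathcal O}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\Dd}{\mathrm D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Irr}{Irr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\title{Block collections on Grassmannians of classical groups}
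\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X={\bf G}/{\bf P}$, where $\bf G$ is a classical group in characteristic zero and $\bf P$ is a maximal parabolic subgroup, or let $X$ be a two--step flag variety. We construct a full exceptional collection of homogeneous vector bundles on $X$ that consists of $\dim X+1$ blocks of mutually orthogonal bundles. This number of blocks is the least possible. It follows that the collection generates a geometric helix, that its endomorphism algebra is Koszul, and that the diagonal of $X$ has a linear resolution of Beilinson's type.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field $\Bbbk$ of characteristic zero. We are interested in full exceptional collections of vector bundles on $X$ that split into $d+1$ \emph{blocks}, the bundles within each block being mutually orthogonal. The models are Beilinson's collection on $\mathbb P^d$ \cite{Be} and Kapranov's collections on Grassmannians and quadrics \cite{Kap}.

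Such a collection carries much more structure than an arbitrary exceptional collection, or even a strong one. By the theory of helices \cite{BP,BrS}, it is strong, its endomorphism algebra is Koszul, and all its iterated block mutations are again strong collections of vector bundles. It is also the starting point of Samokhin's method \cite{Sam} for decomposing Frobenius pushforwards, where it is the first of the two hypotheses of Theorem 4.2. In that paper such collections are found on the flag varieties of groups of rank two. Catanese's conjecture \cite[Conjecture 2.2.1]{Boe} predicts a full strong collection ordered by the Bruhat order, and hence a collection with $d+1$ blocks, on every ${\bf G}/{\bf P}$.

The existence of exceptional collections on homogeneous varieties is by now well understood. Kuznetsov and Polishchuk \cite{KP} constructed collections of the expected length for all classical groups. These were shown to be full and to consist of vector bundles on Lagrangian Grassmannians \cite{KP,Fon}, and then on all symplectic Grassmannians by Guseva and Novikov \cite{GN}. Samokhin and van der Kallen \cite{SvdK} constructed full exceptional collections of complexes on every ${\bf G}/{\bf P}$ over $\mathbb Z$. These results do not bound the number of blocks by $d+1$. Already on the six--dimensional variety ${\rm LGr}(3,6)$, the eight bundles of \cite{KP} form a chain of non--zero morphisms. Our main result is the following.

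\begin{theorem}\label{th:main}
Let $X$ be a Grassmannian of isotropic subspaces in a symplectic or orthogonal vector space, or a variety of two--step flags $A\subset A'\subset V$. Then $\Dd^b(X)$ has a full exceptional collection of homogeneous vector bundles that consists of $\dim X+1$ blocks. In particular, this holds for every ${\bf G}/{\bf P}$ with $\bf G$ of type ${\bf A}$, ${\bf B}$, ${\bf C}$ or ${\bf D}$ and $\bf P$ maximal.
\end{theorem}

The bundles and their blocks are explicit; see Theorems \ref{th:BCD} and \ref{th:A}. The consequences are listed in Proposition \ref{prop:helix}.

The idea is to enlarge the group. An isotropic subspace $A\subset V$, together with a trivialization $A^{\perp}/A\simeq N$, determines a Lagrangian subspace of $V\oplus N$. This presents $X$ as the quotient of an open subset of a Lagrangian Grassmannian $Y$ by the isometry group $\bf H$ of $N$. The parabolic subgroup defining $Y$ has abelian unipotent radical, and morphisms between the relevant bundles on $Y$ can be computed with polynomial functors. We twist these bundles so that their weights along the complement of the open subset lie in nested intervals. We then tensor each of them with all the representations of $\bf H$ that keep the weights in one fixed interval. Fullness is proved by deforming an exterior algebra bundle into a spinor representation.

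Several ingredients are known. For the Lagrangian Grassmannian, the bundles $\Ff^{\kappa}$ below are, up to duality, those of \cite{KP,Fon}; we use them with different twists and different ranges of $\kappa$. The modules ${\sf F}^{\kappa}$ that define them appear in \cite{SS}. The comparison of cohomology on $X$ and $Y$ follows Teleman's quantization argument \cite{Tel}, and our intervals are windows in the sense of \cite{HL}. We do not use the fullness of any previously known collection.

Theorem \ref{th:main} falls short of Catanese's conjecture. It does not treat exceptional groups or longer flags, and in general the order on our bundles is not the Bruhat order of $X$.

Here is the plan of the paper. Sections \ref{sec:poly} and \ref{sec:blocks} contain what we need about polynomial functors and block collections. Section \ref{sec:LGr} gives the vanishing theorem on Lagrangian Grassmannians. Theorem \ref{th:main} is proved in Section \ref{sec:BCD} for the types ${\bf B}$, ${\bf C}$, ${\bf D}$ and in Section \ref{sec:A} for the type $\bf A$. Section \ref{sec:Frob} returns to the Frobenius morphism.

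\subsection*{Notation}
For a partition $\lambda$ we write $|\lambda|$ for its size and $\lambda^T$ for its transpose. It has $\lambda_1$ columns and $\lambda^T_1$ rows. The set of partitions with at most $h$ rows and at most $w$ columns is ${\sf Y}_{h,w}$. Schur functors are denoted $\Sigma^{\lambda}$, with $\Sigma^{(t)}=\Sym^t$. Functors between derived categories are derived, and $\Hom^{\bullet}$ is the graded space of all $\Ext$ groups.

\section{Polynomial functors}\label{sec:poly}

\subsection{Schur functors}
The category of polynomial functors on vector spaces is semisimple, with simple objects $\Sigma^{\lambda}$. For a vector space $U$, the evaluation map $\Hom(B,M)\to\Hom_{{\bf GL}(U)}(B(U),M(U))$ is bijective if $B$ and $M$ have no common constituent with more than $\dim U$ rows. We use the following standard facts \cite[Chapter 2]{Wey}.

If $\Sigma^{\pi}$ occurs in $\Sigma^{\lambda}\otimes\Sigma^{\mu}$, then
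\begin{equation}\label{eq:LR}
\mu\subset\pi,\qquad \pi_i\leq\lambda_1+\mu_i\ \text{ for all } i,\qquad \pi^T_1\leq\lambda^T_1+\mu^T_1 .
\end{equation}
The Cauchy formula reads
\begin{equation}\label{eq:Cauchy}
\Lambda^{\bullet}(U\otimes E)=\bigoplus_{\lambda}\Sigma^{\lambda}U\otimes\Sigma^{\lambda^T}E .
\end{equation}
For a subbundle $\Uu\subset W\otimes\Oo$, the Schur complex is a left resolution of $\Sigma^{\pi}(W/\Uu)$ whose term of degree $-t$ is
\begin{equation}\label{eq:Schur}
\bigoplus_{\alpha\subset\pi,\ |\alpha|=t}\Sigma^{\pi/\alpha}W\otimes\Sigma^{\alpha^T}\Uu .
\end{equation}
Finally, every constituent $\Sigma^{\pi}$ of $\Lambda^t(\Sym^2)$ with $t>0$ satisfies $\pi_1=\pi^T_1+1$.

\subsection{Cofree modules}\label{subsec:cofree}
Let $\n$ be one of the functors $\Sym^2$ and $\Lambda^2$. An \emph{$\n$--module} is a polynomial functor $M$ with an action of the algebra $\Sym(\n)$. For a polynomial functor $B$, consider the Chevalley--Eilenberg complex
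\[
C^{\bullet}(B,M)=\Hom(B\otimes\Lambda^{\bullet}\n,M),
\]
where $\n$ is an abelian Lie algebra acting trivially on $B$.

\begin{definition}
For a partition $\kappa$ put
\[
{\sf F}^{\kappa}=\bigoplus_{\pi}\Sigma^{\pi}\otimes\Hom(\Sym(\n)\otimes\Sigma^{\pi},\Sigma^{\kappa}).
\]
This functor represents $B\mapsto\Hom(\Sym(\n)\otimes B,\Sigma^{\kappa})$. The multiplication in $\Sym(\n)$ makes it an $\n$--module.
\end{definition}

The constituents of ${\sf F}^{\kappa}$ are functors $\Sigma^{\pi}$ with $\pi\subset\kappa$, and $\Sigma^{\kappa}$ occurs once. The Koszul complex $\Lambda^{\bullet}\n\otimes\Sym(\n)$ resolves $\Bbbk$. Hence there is a quasi--isomorphism
\begin{equation}\label{eq:cofree}
C^{\bullet}(B,{\sf F}^{\kappa})=\Hom(B\otimes\Lambda^{\bullet}\n\otimes\Sym(\n),\Sigma^{\kappa})\simeq\Hom(B,\Sigma^{\kappa}).
\end{equation}

\begin{lemma}\label{lem:tensor}
Let $\n$ act on ${\sf F}^{\kappa}\otimes\Sigma^{\alpha^T}$ through the first factor. If the complex $C^{\bullet}(\Sigma^{\lambda},{\sf F}^{\kappa}\otimes\Sigma^{\alpha^T})$ is not acyclic, then $\kappa_i\leq\alpha_i+\lambda_1$ for all $i$. If $\lambda=\emptyset$ and $\alpha=\kappa$, its cohomology is $\Bbbk$, placed in degree $|\kappa|$.
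\end{lemma}

\begin{proof}
By the adjunction between the direct sum and the diagonal, a morphism $B\to M\otimes M'$ is the same as a morphism of bifunctors
\[
B(U\oplus E)\to M(U)\otimes M'(E).
\]
One passes from the first to the second by evaluating on $U\oplus E$ and composing with the two projections. We have $\n(U\oplus E)=\n(U)\oplus(U\otimes E)\oplus\n(E)$. The action on ${\sf F}^{\kappa}$ is natural, so the last two summands act by zero on the quotient ${\sf F}^{\kappa}(U)$ of ${\sf F}^{\kappa}(U\oplus E)$. After the adjunction, the differential of our complex therefore involves $\n(U)$ only. By \eqref{eq:cofree}, applied in the variable $U$, the cohomology in degree $t$ is
\[
\Hom\bigl(\Sigma^{\lambda}(U\oplus E)\otimes\Lambda^t(U\otimes E\oplus\n(E)),\ \Sigma^{\kappa}U\otimes\Sigma^{\alpha^T}E\bigr).
\]
Suppose that this space is non--zero. By \eqref{eq:Cauchy} there are partitions $\lambda'\subset\lambda$ and $\beta$ such that $\Sigma^{\kappa}$ occurs in $\Sigma^{\lambda'}\otimes\Sigma^{\beta}$ and $\beta^T\subset\alpha^T$. Then \eqref{eq:LR} gives $\kappa_i\leq\lambda_1+\alpha_i$. If $\lambda=\emptyset$ and $\alpha=\kappa$, the only contribution is the summand $\Sigma^{\kappa}U\otimes\Sigma^{\kappa^T}E$ of $\Lambda^{|\kappa|}(U\otimes E)$.
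\end{proof}

\section{Block collections and resolutions of the diagonal}\label{sec:blocks}

\begin{definition}
A \emph{block collection} $(\mathbb E_0,\dots,\mathbb E_b)$ is a sequence of disjoint finite sets of exceptional objects such that $\Hom^{\bullet}(E,E')=0$ whenever $E\in\mathbb E_i$, $E'\in\mathbb E_j$, $i\geq j$ and $E\neq E'$. It is \emph{full} if its members generate the category.
\end{definition}

The next statement is due to Bondal and Polishchuk \cite{BP} for blocks of size one; for general blocks see \cite[Section 4]{BrS}. We recall the argument, because it shows why the number of blocks matters.

\begin{proposition}\label{prop:helix}
Let $(\mathbb E_0,\dots,\mathbb E_b)$ be a full block collection of vector bundles on a smooth projective variety $X$ of dimension $d$. Extend it to all integer indices by $\mathbb E_{i-b-1}=\mathbb E_i\otimes\omega_X$. Then $b\geq d$. If $b=d$, the following hold.
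\begin{itemize}
\item[(1)] $\Ext^{>0}(E',E)=0$ for $E'\in\mathbb E_i$, $E\in\mathbb E_j$ and all $i\leq j$. Thus the collection is strong and its helix is geometric.
\item[(2)] The mutation of a block through an adjacent block consists, up to a shift, of vector bundles.
\item[(3)] The endomorphism algebra of the collection, graded by the difference of block numbers, is Koszul.
\item[(4)] There are exceptional bundles $K_E$ and an exact sequence
\[
0\to\bigoplus_{E\in\mathbb E_d}E^{\ast}\boxtimes K_E\to\dots\to\bigoplus_{E\in\mathbb E_0}E^{\ast}\boxtimes K_E\to\Oo_{\Delta}\to0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Any $b+1$ consecutive blocks form a full block collection. Fix $E\in\mathbb E_j$, put $K_0=E$, and define $K_{t+1}$ for $0\leq t<b$ by the triangle
\[
K_{t+1}\to C_t\to K_t,\qquad C_t=\bigoplus_{F\in\mathbb E_{j-t-1}}\Hom^{\bullet}(F,K_t)\otimes F .
\]
Then $K_t[t]$ is the left mutation of $E$ through the $t$ preceding blocks. By Serre duality $K_b[b]=E\otimes\omega_X[d]$. Induction on $t$ shows that $K_t$ and $C_t$ lie in $\Dd^{\geq0}$. Hence $b\geq d$.

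Let $b=d$. For $F\in\mathbb E_{j-t-1}$ we have $\Hom^{\bullet}(K_t,F)=0$, so that
\[
C_t=\bigoplus_F\Hom^{\bullet}(K_{t+1},F)^{\ast}\otimes F .
\]
Descending induction from $K_d=E\otimes\omega_X$ now shows that $C_t$ and $K_t$ lie in $\Dd^{\leq0}$. The triangles are therefore short exact sequences of vector bundles. This proves (2) for left mutations, and right mutations follow by dualizing. We also obtain exact sequences
\begin{equation}\label{eq:linear}
0\to K_t\to C_{t-1}\to\dots\to C_0\to E\to0 .
\end{equation}

Part (1) follows from \eqref{eq:linear} by induction on $j-i$. If $j-i\leq d$, take $t=j-i$ and use $\Hom^{\bullet}(E',K_t)=0$. Otherwise take $t=d$ and use $K_d\in\mathbb E_{j-d-1}$.

For $0\leq j\leq d$ put $K_E=K_j$. The objects $K_E[j]$ form the dual collection, so they correspond to the simple modules over the endomorphism algebra. The sequences \eqref{eq:linear} with $t=j$ give linear projective resolutions of these modules, which is (3). Finally, $\Oo_{\Delta}$ has a filtration with successive factors $\bigoplus_{E\in\mathbb E_j}E^{\ast}\boxtimes K_E[j]$, $j=0,\dots,d$; see \cite[Section 4]{Sam}. The $j$-th factor is a sheaf placed in degree $-j$, and (4) follows.
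\end{proof}

\section{Cohomology of bundles on Lagrangian Grassmannians}\label{sec:LGr}

Let $W$ be a vector space of dimension $2K$ with a non--degenerate symplectic or symmetric form. In the symmetric case assume $K\geq2$. We treat the two cases together, using the notation
\[
\begin{array}{c|cccc}
 & \varepsilon & \delta & \n & \widehat{\bf G}\\ \hline
\text{symplectic} & 1 & 2 & \Sym^2 & {\bf Sp}(W)\\
\text{orthogonal} & -1 & 1 & \Lambda^2 & {\bf Spin}(W)
\end{array}
\]
Let $Y=\widehat{\bf G}/\widehat{\bf P}$ be a connected component of the variety of isotropic subspaces of dimension $K$. Let $\Uu$ be the tautological bundle and $U$ its fibre at the base point. The unipotent radical of $\widehat{\bf P}$ is abelian, with Lie algebra $\n(U)$. The Levi factor is ${\bf GL}(U)$ or a double cover of it. We have $W/\Uu=\Uu^{\ast}$ and $T_Y=\n(\Uu)^{\ast}$.

Put $\Oo(c)=(\det\Uu^{\ast})^{c}$. This is an equivariant line bundle whenever $2c\in\delta\mathbb Z$. If $M$ is an $\n$--module of finite length, then $M(U)$ is a $\widehat{\bf P}$--module. We write $\Ff^{\kappa}$ for the equivariant bundle with fibre ${\sf F}^{\kappa}(U)$. It is filtered by bundles $\Sigma^{\pi}\Uu$ with $\pi\subset\kappa$, among which $\Sigma^{\kappa}\Uu$ occurs once.

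\begin{proposition}\label{prop:LGr}
Let $h,w,h',w'$ be non--negative integers with
\[
h+w=h'+w'=K+\varepsilon,
\]
and assume that $e=w'-w$ is divisible by $\delta$. Let $\kappa\in{\sf Y}_{h,w}$ and $\kappa'\in{\sf Y}_{h',w'}$.
\begin{itemize}
\item[(a)] If $\Hom^{\bullet}_Y(\Ff^{\kappa},\Ff^{\kappa'}(e/2))\neq0$, then $e\geq0$ and $\kappa'_i\leq\kappa_i+e$ for all $i$.
\item[(b)] The bundle $\Ff^{\kappa}$ is exceptional.
\end{itemize}
\end{proposition}

\begin{proof}
Put $c=e/2$. The dual of $\Ff^{\kappa}$ is filtered by the bundles $\Sigma^{\pi}(W/\Uu)$, $\pi\subset\kappa$. By \eqref{eq:Schur} it is an iterated extension of objects $\Sigma^{\alpha^T}\Uu[|\alpha|]$ with $\alpha\subset\kappa$, and $\alpha=\kappa$ occurs once. So we have to study ${\rm H}^{\bullet}(Y,\Mm(c))$, where $\Mm$ is the bundle attached to the $\n$--module
\[
M={\sf F}^{\kappa'}\otimes\Sigma^{\alpha^T},\qquad\alpha\subset\kappa .
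\]
By \eqref{eq:LR}, each constituent $\Sigma^{\pi}$ of $M$ satisfies
\begin{equation}\label{eq:size}
\pi_1\leq w'+h=K+\varepsilon+e,\qquad \pi^T_1\leq h'+w=K+\varepsilon-e .
\end{equation}

We first apply Bott's theorem \cite[Chapter 4]{Wey} to $\Sigma^{\pi}\Uu(c)$. Its weight is $\chi=(c-\pi_K,\dots,c-\pi_1)$. The half sum of the positive roots is $\rho=(K,\dots,1)$ or $(K-1,\dots,0)$, so that $\rho_1+\rho_K=K+\varepsilon$. By \eqref{eq:size}, all the coordinates of $\chi+\rho$ lie between $-(c+\rho_1)$ and $c+\rho_1$. The Weyl group acts by signed permutations. Consequently, if an irreducible $\widehat{\bf G}$--module $L$ occurs in ${\rm H}^{\bullet}(Y,\Mm(c))$, then all the coordinates of all its weights lie in $c+\mathbb Z$ and have absolute value at most $c$. In particular, the cohomology vanishes if $e<0$.

Let $e\geq0$. The multiplicity space of $L$ in ${\rm H}^{\bullet}(Y,\Mm(c))$ is
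\begin{equation}\label{eq:mult}
\Ext^{\bullet}_{\widehat{\bf P}}\bigl(L\otimes(\det U)^{c},M(U)\bigr).
\end{equation}
The weights of $L\otimes(\det U)^c$ have integer coordinates between $0$ and $e$. Its composition factors are therefore modules $\Sigma^{\lambda}U$ with $\lambda_1\leq e$. The groups $\Ext^{\bullet}_{\widehat{\bf P}}(\Sigma^{\lambda}U,M(U))$ are computed by the complex
\[
\Hom_{{\bf GL}(U)}\bigl(\Sigma^{\lambda}U\otimes\Lambda^{\bullet}\n(U),M(U)\bigr).
\]

We claim that this complex equals $C^{\bullet}(\Sigma^{\lambda},M)$. It is enough to see that the common constituents of $\Sigma^{\lambda}\otimes\Lambda^{\bullet}\n$ and $M$ have at most $K$ rows. This follows from \eqref{eq:size}, unless $\varepsilon=1$ and $e=0$. In that case $\lambda=\emptyset$, and a non--trivial common constituent $\Sigma^{\pi}$ occurs in $\Lambda^{\bullet}(\Sym^2)$. Hence $\pi^T_1=\pi_1-1\leq K$, again by \eqref{eq:size}.

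By Lemma \ref{lem:tensor}, the space \eqref{eq:mult} vanishes unless $\kappa'_i\leq\alpha_i+e$ for all $i$. Since $\alpha\subset\kappa$, this proves (a). For (b) take $e=0$ and $\kappa'=\kappa$. Then $L$ is trivial and only $\alpha=\kappa$ contributes. Its contribution is $\Bbbk$, in total degree $|\kappa|-|\kappa|=0$.
\end{proof}

\section{Isotropic Grassmannians}\label{sec:BCD}

\subsection{The collection}
Let $V$ be a symplectic or orthogonal space of dimension $2k+m$, where $k\geq1$. Let $X$ be the variety of isotropic subspaces $A\subset V$ of dimension $k$, and let $\A$ be its tautological bundle. In the orthogonal case we assume $m\geq1$. Nothing is lost, since a component of ${\rm OGr}(k,2k)$ is isomorphic to ${\rm OGr}(k-1,2k-1)$. Put
\[
q(s)=sm+\frac{s(s+\varepsilon)}{2},\qquad\text{so that}\qquad d=\dim X=q(k).
\]

Choose a space $N$ of dimension $m$ with a form of the same type. We apply Section \ref{sec:LGr} to the orthogonal sum $W=V\oplus N$, for which $K=k+m$. Let
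\[
Y^{\circ}=\{U\in Y\ :\ U\cap N=0\}.
\]
For $U\in Y^{\circ}$ the projection $U\to N$ is onto, so $A=U\cap V$ is a point of $X$. The projection to $V$ identifies $U$ with $A^{\perp}$, and $U/A$ is the graph of an anti--isometry $A^{\perp}/A\to N$. Conversely, every such graph defines a maximal isotropic subspace of $W$. In the orthogonal case a reflection of $N$ exchanges the two families of these subspaces. Hence $Y^{\circ}\to X$ is a torsor under ${\bf Sp}(N)$ or ${\bf SO}(N)$.

Let ${\bf H}\subset\widehat{\bf G}$ be the preimage of this group. In the orthogonal case let $z\in\bf H$ generate the kernel of ${\bf Spin}(W)\to{\bf SO}(W)$. In the symplectic case put $z=1$. An $\bf H$--equivariant bundle on $Y$ on which $z$ acts trivially descends to a bundle on $X$, which we denote by the same symbol. For example, $\Uu$ descends to $\A^{\perp}$.

For $s\in\delta\mathbb Z_{\geq0}$, let $\Irr_s$ be the finite set of irreducible representations of $\bf H$ on which $z$ acts by $(-1)^s$, and whose weights have all their standard coordinates in $[-s/2,s/2]$.

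\begin{definition}
A \emph{label} is a triple $a=(s,\kappa,R)$, where
\[
s\in\delta\mathbb Z,\quad 0\leq s\leq k,\qquad \kappa\in{\sf Y}_{m+s+\varepsilon,\,k-s},\qquad R\in\Irr_s .
\]
We attach to it a bundle and a degree:
\[
\Ee_a=\Ff^{\kappa}(-s/2)\otimes R,\qquad\deg a=|\kappa|+q(s).
\]
\end{definition}

The element $z$ acts trivially on $\Ee_a$. The resulting bundle on $X$ is homogeneous, because ${\bf Sp}(V)$, respectively ${\bf Spin}(V)$, commutes with $\bf H$. We shall use the identity
\begin{equation}\label{eq:q}
q(s+e)-q(s)=e(m+s+\varepsilon)+\frac{e(e-\varepsilon)}{2}.
\end{equation}
Taking $e=k-s$ shows that $0\leq\deg a\leq d$ for every label.

\begin{theorem}\label{th:BCD}
The sets $\mathbb E_i=\{\Ee_a:\deg a=d-i\}$, $0\leq i\leq d$, form a full block collection on $X$. Moreover, if $a=(s,\kappa,R)$ and $a'=(s',\kappa',R')$ are labels with $\Hom^{\bullet}_X(\Ee_a,\Ee_{a'})\neq0$, then
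\begin{equation}\label{eq:order}
s'\leq s\qquad\text{and}\qquad\kappa'_i+s'\leq\kappa_i+s\ \text{ for all } i .
\end{equation}
\end{theorem}

The proof takes the next two subsections. None of the blocks is empty, by the inequality $b\geq d$ of Proposition \ref{prop:helix}.

\subsection{Orthogonality}

\begin{lemma}\label{lem:quant}
For any two labels, $\Hom^{\bullet}_X(\Ee_a,\Ee_{a'})=\Hom^{\bullet}_Y(\Ee_a,\Ee_{a'})^{\bf H}$.
\end{lemma}

\begin{proof}
Put $\Mm=\Ee_a^{\ast}\otimes\Ee_{a'}$. The left hand side is ${\rm H}^{\bullet}(Y^{\circ},\Mm)^{\bf H}$. Stratify $Y\setminus Y^{\circ}$ by the $\bf H$--orbit of the isotropic subspace $U\cap N$. It suffices to show that the local cohomology of $\Mm$ along each stratum has no $\bf H$--invariants.

Fix an isotropic subspace $I\subset N$ of dimension $i\geq1$, and let ${\bf Q}\subset{\bf H}$ be its stabilizer. The corresponding stratum is the smooth locally closed subvariety
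\[
S={\bf H}\times^{\bf Q}Z,\qquad Z=\{U\in Y\ :\ U\cap N=I\}.
\]
Here $Z$ is open in a component of the Lagrangian Grassmannian of $I^{\perp}/I$, the orthogonal being taken in $W$. Let $\sigma$ be a rational cocharacter of $\bf H$ with the weights $1$, $0$, $-1$ on $I$, $I^{\perp}/I$, $W/I^{\perp}$. It fixes $Z$ pointwise. It is central in a Levi factor of $\bf Q$, and has positive weights on the nilradical $\mathfrak u$ of ${\rm Lie}\,\bf Q$.

On $\Uu|_Z$ the cocharacter $\sigma$ has the weight $1$ with multiplicity $i$, and its other weights are zero. So its weights on $\Ff^{\kappa}|_Z$ lie in $[0,i(k-s)]$, and its weight on $\Oo(-s/2)|_Z$ is $is/2$. Its weights on $R$ lie in $[-is/2,is/2]$. Thus the weights on $\Ee_a|_Z$ lie in $[0,ik]$ for every label $a$, and the weights on $\Mm|_Z$ are at most $ik$.

Let $\Nn$ be the normal bundle of $S$. It is a quotient of $T_Y|_S=\n(\Uu)^{\ast}|_S$, so its weights on $Z$ are non--positive. The weight of $\det T_Y$ on $Z$ is $-i(K+\varepsilon)$. The weight of $\det T_S$ is that of the determinant of the tangent space to ${\bf H}/{\bf Q}$, namely $-i(m-2i)-i(i+\varepsilon)$. Hence the weight of $\det\Nn$ is $-i(k+i)$.

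The only non--zero local cohomology sheaf of $\Mm$ along $S$ has an exhaustive filtration with the factors
\[
\mathcal G_t=\Sym^t\Nn\otimes\det\Nn\otimes\Mm|_S,\qquad t\geq0 .
\]
All the weights of $\sigma$ on $\mathcal G_t|_Z$ are at most $-i^2<0$. The space ${\rm H}^{\bullet}(S,\mathcal G_t)^{\bf H}$ is the $\bf Q$--equivariant cohomology of $\mathcal G_t|_Z$. It is the limit of a spectral sequence that starts with the Levi invariants in $\Lambda^{\bullet}\mathfrak u^{\ast}\otimes{\rm H}^{\bullet}(Z,\mathcal G_t|_Z)$. These invariants vanish, since all the weights of $\sigma$ there are negative.
\end{proof}

By the lemma, with $e=s-s'$,
\[
\Hom^{\bullet}_X(\Ee_a,\Ee_{a'})=\Bigl(\Hom^{\bullet}_Y\bigl(\Ff^{\kappa},\Ff^{\kappa'}(e/2)\bigr)\otimes R^{\ast}\otimes R'\Bigr)^{\bf H}.
\]
Assume that this space is non--zero. Proposition \ref{prop:LGr} applies, because $(m+s+\varepsilon)+(k-s)=K+\varepsilon$, and it gives \eqref{eq:order}. There are three cases.
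\begin{itemize}
\item If $e=0$ and $\kappa'=\kappa$, the space is $\Hom_{\bf H}(R,R')$. Then $a=a'$ and the space is $\Bbbk$.
\item If $e=0$ and $\kappa'\neq\kappa$, then $\kappa'\subsetneq\kappa$, so $\deg a'<\deg a$.
\item If $e>0$, then $e(e-\varepsilon)>0$, as $e\geq\delta$. Since $\kappa'$ has at most $m+s'+\varepsilon$ rows, \eqref{eq:order} and \eqref{eq:q} give
\[
|\kappa'|-|\kappa|\leq e(m+s'+\varepsilon)<q(s)-q(s').
\]
Again $\deg a'<\deg a$.
\end{itemize}
Therefore $(\mathbb E_0,\dots,\mathbb E_d)$ is a block collection.

\subsection{Fullness}\label{subsec:full}
An exceptional collection generates an admissible subcategory. It therefore suffices to prove that an object $M\in\Dd^b(X)$ with ${\rm H}^{\bullet}(X,M\otimes\Ee_a)=0$ for all labels $a$ is zero. Fix such an $M$, and call an object $\mathcal G$ \emph{null} if ${\rm H}^{\bullet}(X,M\otimes\mathcal G)=0$. Null objects form a triangulated subcategory. Induction on $|\kappa|$ shows that $\Sigma^{\kappa}\Uu(-s/2)\otimes R$ is null for every label $(s,\kappa,R)$. We now remove the bound on the number of rows.

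\begin{lemma}\label{lem:rows}
Let $s\in\delta\mathbb Z$, $0\leq s\leq k$, and let $R\in\Irr_s$. Then $\Sigma^{\lambda}\Uu(-s/2)\otimes R$ is null for every partition $\lambda$ with at most $k-s$ columns.
\end{lemma}

\begin{proof}
We use induction on $w=k-s$. The case $w=0$ is clear. Let $E$ be a vector space of dimension $w\geq1$. Put $\p=\Lambda^2E$ in the symplectic case and $\p=\Sym^2E$ in the orthogonal case. Then
\[
\n(U)\otimes\p\subset\Lambda^2(U\otimes E),\qquad\det\p=(\det E)^{w-\varepsilon}.
\]
For $\phi\in\p$, let $x\in\n(U)$ act on $\Lambda^{\bullet}(U\otimes E)$ by multiplication by $x\otimes\phi$. These operators commute and are nilpotent. Together with the action of ${\bf GL}(U)$ they define a $\widehat{\bf P}$--module, hence a bundle $\B_{\phi}$ on $Y$ and on $X$. As $\phi$ varies we obtain a ${\bf GL}(E)$--equivariant bundle $\B$ on $X\times\p$. Let $C$ be the pushforward to $\p$ of $M\otimes\B(-s/2)\otimes R$. It is an equivariant perfect complex, and by \eqref{eq:Cauchy} its derived fibre at the origin is
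\[
C_0=\bigoplus_{\lambda\in{\sf Y}_{K,w}}{\rm H}^{\bullet}\bigl(X,M\otimes\Sigma^{\lambda}\Uu(-s/2)\otimes R\bigr)\otimes\Sigma^{\lambda^T}E .
\]
We must show that $C_0=0$.

We first prove that $C$ is supported at the origin. Let $\phi\neq0$. There is a decomposition $E=E_1\oplus E_2$, $\phi=\phi_1+\phi_2$, in which $\dim E_1=\delta$ and $\phi_1$ is non--degenerate. Then $\B_{\phi}=\B_{\phi_1}\otimes\B_{\phi_2}$. The form on $W$ and the element $\phi_1$ make $W\otimes E_1$ an orthogonal space, with the maximal isotropic subspace $U\otimes E_1$. Its full spinor module $\sf S$ is a representation of $\widehat{\bf G}$. The standard model of this module is
\[
{\sf S}=\Lambda^{\bullet}(U\otimes E_1)\otimes(\det U)^{-\delta/2},
\]
where $\Lambda^2(U\otimes E_1)$ acts by multiplication. Hence $\B_{\phi_1}\simeq{\sf S}\otimes\Oo(-\delta/2)$ as an equivariant bundle on $Y$.

The weights of $\sf S$ have coordinates in $[-\delta/2,\delta/2]$, and $z$ acts on $\sf S$ by $(-1)^{\delta}$. So ${\sf S}\otimes R$ is a direct sum of members of $\Irr_{s+\delta}$. The bundle $\B_{\phi_2}$ is filtered by bundles $\Sigma^{\lambda}\Uu$ with $\lambda_1\leq w-\delta$. By the induction hypothesis $\B_{\phi}(-s/2)\otimes R$ is null. Thus the fibre of $C$ at $\phi$ vanishes.

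Now suppose that $C\neq0$. The weights of ${\bf GL}(E)$ on $C_0$ have all their coordinates at most $K$. The minimal equivariant free resolution of $C$ has underlying module $C_0\otimes\Sym(\p^{\ast})$, and the weights of $\p^{\ast}$ have non--positive coordinates. So the weights on the cohomology of $C$ also have coordinates at most $K$.

Let ${\rm H}^j(C)$ be the lowest non--zero cohomology module. It has finite length, so its socle $L$ is non--zero. Computing $C_0$ with the Koszul resolution of the origin gives
\[
{\rm H}^{j-\dim\p}(C_0)=L\otimes\det\p^{\ast}.
\]
The weights of this non--zero module have coordinates at most
\[
K-(w-\varepsilon)=m+s+\varepsilon .
\]
Hence some $\lambda\in{\sf Y}_{m+s+\varepsilon,\,w}$ contributes to $C_0$. This is impossible, since $(s,\lambda,R)$ is then a label.
\end{proof}

Let $A_0\in X$ be any point. The form on $V$ gives a morphism $\Uu\otimes A_0=\A^{\perp}\otimes A_0\to\Oo_X$, which vanishes exactly at the point $A_0$. By \eqref{eq:Cauchy}, the terms of its Koszul complex $\mathcal K$ are sums of bundles $\Sigma^{\lambda}\Uu$ with $\lambda_1\leq k$. They are null by Lemma \ref{lem:rows} with $s=0$. So $M\otimes\mathcal K$ is supported at one point and has no cohomology. It is therefore zero, and $A_0$ is not in the support of $M$. Since $A_0$ was arbitrary, $M=0$. This completes the proof of Theorem \ref{th:BCD}. \qed

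\subsection{Examples}

\begin{example}
Let $X$ be a quadric, so that $k=1$ and $d=m$. The labels with $s=0$ give one bundle $\Ff^{(1^t)}$ in each degree $0\leq t<m$, filtered by the bundles $\Lambda^{t-2j}\A^{\perp}$. The labels with $s=1$ give one or two spinor bundles, in degree $m$.
\end{example}

\begin{example}
Let $X={\rm IGr}(2,6)$, so that $m=2$ and $d=7$. The labels with $s=0$ give the ten bundles $\Ff^{\kappa}$, $\kappa\in{\sf Y}_{3,2}$. The block of degree $7$ consists of $\det\A$ and $\det\A\otimes\A^{\perp}/\A$. The sizes of $\mathbb E_0,\dots,\mathbb E_7$ are $2,1,1,2,2,2,1,1$.
\end{example}

\section{Two--step flag varieties}\label{sec:A}

\subsection{The collection}
Let $\dim V=k+m+l$, where $k,l\geq1$ and $m\geq0$. Let $X$ be the variety of flags $A\subset A'\subset V$ with $\dim A=k$ and $\dim A'=k+m$. Its dimension is $d=(k+l)m+kl$. For $m=0$ it is a Grassmannian.

Choose $N$ of dimension $m$, and put $W=V\oplus N$, $\widehat{\bf G}={\bf GL}(W)$ and ${\bf H}={\bf GL}(N)$. Let $Y$ be the Grassmannian of subspaces $U\subset W$ of dimension $K=k+m$. Besides $\Uu$, it carries the bundle $\bar\Uu=(W/\Uu)^{\ast}$ of rank $\bar K=l+m$. Put $\Oo(1)=\det\Uu^{\ast}$.

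Let $Y^{\circ}$ consist of the subspaces $U$ that meet $N$ trivially and project onto $N$. Such a $U$ gives the flag in which $A=U\cap V$ and $A'$ is the projection of $U$ to $V$. The quotient $U/A$ is the graph of an isomorphism $A'/A\to N$. So $Y^{\circ}\to X$ is an $\bf H$--torsor.

We now use polynomial functors of two variables $(U,\bar U)$, and take $\n=U\otimes\bar U$. The construction of Subsection \ref{subsec:cofree}, applied to $\Sigma^{\kappa}U\otimes\Sigma^{\bar\kappa}\bar U$, gives an $\n$--module ${\sf F}^{\kappa,\bar\kappa}$ and an equivariant bundle $\Ff^{\kappa,\bar\kappa}$ on $Y$. Let $\Irr_s$ be the set of irreducible $\bf H$--modules whose weights have all their coordinates in $[-s,0]$.

A \emph{label} is now a quadruple $a=(s,\kappa,\bar\kappa,R)$ with
\[
0\leq s\leq\min(k,l),\qquad\kappa\in{\sf Y}_{m+s,\,l-s},\qquad\bar\kappa\in{\sf Y}_{m+s,\,k-s},\qquad R\in\Irr_s .
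\]
We put
\[
\Ee_a=\Ff^{\kappa,\bar\kappa}(-s)\otimes R,\qquad\deg a=|\kappa|+|\bar\kappa|+s(2m+s).
\]
Then $0\leq\deg a\leq d-(k-s)(l-s)\leq d$.

\begin{theorem}\label{th:A}
The sets $\mathbb E_i=\{\Ee_a:\deg a=d-i\}$, $0\leq i\leq d$, form a full block collection on $X$.
\end{theorem}

\begin{proof}
We follow the steps of Sections \ref{sec:LGr} and \ref{sec:BCD}, and give the estimates that change.

\emph{Step 1: morphisms on $Y$.} Let $a,a'$ be labels and put $e=s-s'$. We have $\Uu^{\ast}=W^{\ast}/\bar\Uu$ and $\bar\Uu^{\ast}=W/\Uu$. By \eqref{eq:Schur}, the computation of $\Hom^{\bullet}_Y(\Ff^{\kappa,\bar\kappa},\Ff^{\kappa',\bar\kappa'}(e))$ reduces to that of ${\rm H}^{\bullet}(Y,\Mm(e))$ for
\[
M={\sf F}^{\kappa',\bar\kappa'}\otimes\Sigma^{\bar\alpha^T}U\otimes\Sigma^{\alpha^T}\bar U,\qquad\alpha\subset\kappa,\quad\bar\alpha\subset\bar\kappa .
\]
A constituent $\Sigma^{\pi}U\otimes\Sigma^{\bar\pi}\bar U$ of $M$ satisfies
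\begin{equation}\label{eq:sizeA}
\pi_1\leq\bar K+e,\qquad\bar\pi_1\leq K+e,\qquad\pi^T_1\leq K-e,\qquad\bar\pi^T_1\leq\bar K-e .
\end{equation}
After the twist by $\Oo(e)$ its weight is $\chi=(e-\pi_K,\dots,e-\pi_1,\bar\pi_1,\dots,\bar\pi_{\bar K})$. For $\rho=(K+\bar K-1,\dots,0)$, the coordinates of $\chi+\rho$ lie between $0$ and $K+\bar K-1+e$. By Bott's theorem the cohomology vanishes if $e<0$. If $e\geq0$, it involves only modules $L=\Sigma^{\gamma}W^{\ast}$, where $\gamma$ is a partition with $\gamma_1\leq e$.

The composition factors of $L\otimes(\det U)^e$ are modules $\Sigma^{\lambda}U\otimes\Sigma^{\bar\lambda}\bar U$ with $\lambda_1,\bar\lambda_1\leq e$. By the last two inequalities in \eqref{eq:sizeA}, the equivariant $\Ext$ groups from such a factor to $M(U,\bar U)$ can be computed in polynomial functors. The proof of Lemma \ref{lem:tensor} identifies the $t$-th group with the space of morphisms from
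\[
\Sigma^{\lambda}(U\oplus E)\otimes\Sigma^{\bar\lambda}(\bar U\oplus\bar E)\otimes\Lambda^t\bigl(U\otimes\bar E\ \oplus\ E\otimes\bar U\ \oplus\ E\otimes\bar E\bigr)
\]
to $\Sigma^{\kappa'}U\otimes\Sigma^{\bar\kappa'}\bar U\otimes\Sigma^{\bar\alpha^T}E\otimes\Sigma^{\alpha^T}\bar E$. By \eqref{eq:Cauchy} and \eqref{eq:LR}, this space vanishes unless $\kappa'_i\leq\alpha_i+e$ and $\bar\kappa'_i\leq\bar\alpha_i+e$ for all $i$. It follows as before that $\Ff^{\kappa,\bar\kappa}$ is exceptional, and that $\Hom^{\bullet}_Y(\Ee_a,\Ee_{a'})\neq0$ implies
\begin{equation}\label{eq:orderA}
e\geq0,\qquad\kappa'_i\leq\kappa_i+e,\qquad\bar\kappa'_i\leq\bar\kappa_i+e\quad\text{for all } i .
\end{equation}

\emph{Step 2: morphisms on $X$.} Stratify $Y\setminus Y^{\circ}$ by the $\bf H$--orbit of the flag $I\subset J\subset N$, where $I=U\cap N$ and $J$ is the projection of $U$ to $N$. Let $i=\dim I$ and $j=\dim N/J$, so that $(i,j)\neq(0,0)$. Let $\sigma$ have the weights $1$, $0$, $-1$ on $I$, $J/I$, $N/J$. It fixes pointwise the fibre $Z$ of the stratum over this flag.

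On $\Uu|_Z$ and $\bar\Uu|_Z$ the weight $1$ occurs $i$ and $j$ times, and the other weights are zero. The weights on the three factors of $\Ee_a|_Z$ lie in
\[
[0,\,i(l-s)+j(k-s)],\qquad\{is\},\qquad[-is,\,js].
\]
So the weights on $\Ee_a|_Z$ lie in $[0,il+jk]$. The normal bundle of the stratum has non--positive weights, and its determinant has the weight
\[
-(i\bar K+jK)+i(m-i)+j(m-j)=-(il+jk)-i^2-j^2 .
\]
The proof of Lemma \ref{lem:quant} now gives $\Hom^{\bullet}_X(\Ee_a,\Ee_{a'})=\Hom^{\bullet}_Y(\Ee_a,\Ee_{a'})^{\bf H}$.

Suppose that this space is non--zero. If $e>0$, then \eqref{eq:orderA} gives
\[
\deg a'-\deg a\leq2e(m+s')-e(2m+2s'+e)=-e^2<0 .
\]
If $e=0$, then either $\deg a'<\deg a$, or $a=a'$ and the space is $\Bbbk$. So we have a block collection.

\emph{Step 3: fullness.} Define null objects as in Subsection \ref{subsec:full}. We show, by descending induction on $s\leq\min(k,l)$, that
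\[
\Sigma^{\lambda}\Uu\otimes\Sigma^{\bar\lambda}\bar\Uu(-s)\otimes R
\]
is null whenever $\lambda_1\leq l-s$, $\bar\lambda_1\leq k-s$ and $R\in\Irr_s$. Take spaces $E,\bar E$ of dimensions $l-s$ and $k-s$, and put $\p=E\otimes\bar E$. Multiplication by the elements of $\n\otimes\phi$, $\phi\in\p$, deforms $\Lambda^{\bullet}(\Uu\otimes E\oplus\bar\Uu\otimes\bar E)$ to a bundle $\B_{\phi}$. Define the complex $C$ on $\p$ as in Lemma \ref{lem:rows}.

A non--zero $\phi$ has a direct summand $\phi_1$ of rank one. The spinor module of $W\oplus W^{\ast}$ has the two models attached to the maximal isotropic subspaces $U\oplus\bar U$ and $W^{\ast}$. Comparing them gives $\B_{\phi_1}\simeq\Lambda^{\bullet}W^{\ast}\otimes\Oo(-1)$. The module $\Lambda^{\bullet}W^{\ast}\otimes R$ is a sum of members of $\Irr_{s+1}$. By induction, $C$ is supported at the origin.

We have $\det\p=(\det E)^{k-s}\otimes(\det\bar E)^{l-s}$ and $K-(k-s)=\bar K-(l-s)=m+s$. If $C\neq0$, the socle argument of Lemma \ref{lem:rows} produces a contribution to $C_0$ in which both $\lambda$ and $\bar\lambda$ have at most $m+s$ rows. Such a pair belongs to a label, a contradiction. So $C=0$, which completes the induction.

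Finally, a point $(A_0\subset A'_0)$ of $X$ is the zero locus of the natural morphism
\[
\Uu\otimes(V/A'_0)^{\ast}\ \oplus\ \bar\Uu\otimes A_0\to\Oo_X .
\]
Its Koszul complex is null by the case $s=0$. Fullness follows as before.
\end{proof}

Theorems \ref{th:BCD} and \ref{th:A} together prove Theorem \ref{th:main}.

\subsection{Type ${\bf A}_2$}
Let $k=l=m=1$. In the notation of \cite{Sam}, the four blocks on ${\bf SL}_3/{\bf B}$ are
\[
\{\mathcal L_{-\omega_1},\mathcal L_{-\omega_2}\},\qquad\{\Ff^{(1),(1)}\},\qquad\{\Psi_1^{\omega_1},\Psi_1^{\omega_2}\},\qquad\{\Oo\}.
\]
The bundle $\Ff^{(1),(1)}$ has rank five. This is the collection of \cite[Lemma 6.1]{Sam}, after the mutation of $\mathcal L_{-\rho}$ through the adjacent block.

\section{The Frobenius morphism}\label{sec:Frob}

\begin{corollary}
Fix the type and the dimensions in Theorem \ref{th:main}. For all sufficiently large primes $p$, the corresponding variety $X$ over an algebraically closed field of characteristic $p$ has a full collection of vector bundles with $d+1$ blocks. For every $n\geq1$ there is a spectral sequence
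\[
{\rm E}_1^{-j,i}=\bigoplus_{E\in\mathbb E_j}{\rm H}^i(X,{\sf F}_n^{\ast}E^{\ast})\otimes K_E\ \Longrightarrow\ {{\sf F}_n}_{\ast}\Oo_X,\qquad0\leq i,j\leq d,
\]
where ${\sf F}_n$ is the $n$-th Frobenius morphism.
\end{corollary}

\begin{proof}
The bundles and the resolution of the diagonal are defined over a finitely generated subring of $\Bbbk$. After localizing this ring, we may assume that the resolution is exact on every fibre, and that the finitely many $\Ext$ groups between the bundles are free and commute with base change. The ring has closed points of every sufficiently large characteristic. This gives the first statement. The second follows by applying Proposition \ref{prop:helix}(4) to ${{\sf F}_n}_{\ast}\Oo_X$ and using the projection formula.
\end{proof}

\begin{remark}
The first hypothesis of \cite[Theorem 4.2]{Sam} thus holds for all these varieties in large characteristic. The second one, that the cohomology of the Frobenius pullbacks is concentrated in the prescribed degrees, cannot hold in general. It would force ${\sf F}_{\ast}\Oo_X$ to have no higher self--extensions, and this fails on ${\rm Gr}(2,n)$ for $n\geq5$ and large $p$ \cite{RSV}.
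\end{remark}

\end{document}
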